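\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{a4}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mB}{\mathcal B}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mP}{\mathcal P}
\newcommand{\mR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

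\title{Enriques Surfaces -- Selmer groups and the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J28; 14G12, 14J27, 11G05}

\keywords{Enriques surface, K3 surface, Hasse principle, genus one fibration, Selmer group, quadratic twist}


\begin{abstract}
We prove the Hasse principle for almost all Enriques surfaces over $\Q$ in split Horikawa form, counted in suitable boxes, and for their K3 covers.
Almost all the locally soluble surfaces have a Zariski dense set of rational points.
The surfaces in question are dense in the ten-dimensional moduli space, and no Kummer structure is needed.
The proof combines two-descent on a genus one fibration, a lattice construction and orbit counting with the recent Selmer converse theorem for elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

An Enriques surface over a number field acquires a dense set of rational points after a finite extension \cite{BT}.
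Over the ground field it is hard to decide whether there is a single one.
Obstructions come from the Brauer groups of the surface and of its K3 cover \cite{HaSk}, \cite{VAV}, \cite{BBMPV}.
This is the background to Beauville's comparison of the two groups \cite{Beau} and to the families constructed by Garbagnati and Sch\"utt \cite{GS}.
Here we take up the other half of the problem, which is to produce rational points from local ones.

We use Horikawa's model. Consider the forms of bidegree $(4,4)$
\begin{equation}
\label{eq:F}
F=\sum_{j=0}^4 a_j(s,t)\,x^{4-j}y^j,\qquad
a_j=\sum_{\substack{0\le i\le 4\\ i\equiv j \bmod 2}} c_{ij}\,s^{4-i}t^i,\qquad c_{ij}\in\Z .
\end{equation}
For general $F$ and any integer $d\neq0$, the double cover of $\PP^1\times\PP^1$
\[
X=X_{d,F}:\;\;\; dz^2=F(s,t,x,y)
\]
is a K3 surface with Enriques involution $\tau(s,t,x,y,z)=(s,-t,x,-y,-z)$.
We write $Y=Y_{d,F}=X/\tau$.

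Fix any separable leading form $a_0$ of the shape \eqref{eq:F}.
Let $\mF(H)$ be the set of those $F$ with this leading form which satisfy $|c_{ij}|\le H^j$ for $j\geq 1$.
For a set $A$ of pairs $(d,F)$, let $\mu_{D,H}(A)$ be its proportion among the pairs with $0<|d|\le D$ and $F\in\mF(H)$.
The \emph{upper density} of $A$ is
\[
\bar\mu(A)=\limsup_{D\to\infty}\;\limsup_{H\to\infty}\;\mu_{D,H}(A).
\]
We call it the \emph{density} if the lower limits give the same number.

\begin{Theorem}
\label{thm}
Let $a_0$ be any separable leading form.
\begin{enumerate}
\item
Outside a set of pairs $(d,F)$ of density zero, the Enriques surface $Y=Y_{d,F}$ satisfies
\[
Y(\Q_v)\neq\emptyset\text{ for all places $v$}\;\;\Longrightarrow\;\; Y(\Q)\text{ is Zariski dense in $Y$}.
\]
\item
The pairs with $Y(\Q)\ne\emptyset$ have positive density, equal to the product of the local probabilities that $Y(\Q_v)\neq\emptyset$.
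\end{enumerate}
\end{Theorem}

The local probabilities refer to the uniform measure on $\Z_p^{11}$ resp.~$[-1,1]^{11}$ for $d$ and the ten free coefficients of $F$.
As $a_0$ varies, the surfaces in Theorem \ref{thm} are Zariski dense in the moduli space of Enriques surfaces.
We deduce the theorem from a quantitative form of its counterpart for the covers.

\begin{Theorem}
\label{thm2}
Both statements of Theorem \ref{thm} hold for the K3 surfaces $X_{d,F}$ in place of $Y_{d,F}$.
\end{Theorem}

Skorobogatov has conjectured that the Brauer--Manin obstruction is the only obstruction to the Hasse principle on K3 surfaces.
Swinnerton-Dyer's method gives cases of this conjecture for Kummer surfaces \cite{SSD}, \cite{HpSk} and for genus one pencils whose Jacobian has rational two-torsion \cite{CSS}.
These results assumed the finiteness of Tate--Shafarevich groups.
Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} have recently made several of them unconditional over $\Q$ by means of the Selmer converse theorem of \cite{OA}.
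The cover of a general Enriques surface, however, has no Kummer structure and no such pencil.
Statistical Hasse principles are known for Fano hypersurfaces \cite{BLS}, \cite{BZ} and conic bundles \cite{FS}, but we are not aware of one for Enriques surfaces.

We also use the converse theorem, which at present is available in preprint form.
It is stated as Theorem \ref{thm:conv}, and it enters only in the last line of the proof of Proposition \ref{prop:crit}.
The finiteness of Tate--Shafarevich groups would serve equally well there.

The rational points will lie on a fiber of a genus one fibration whose two-Selmer group is $\Z/2\Z$.
To find it, we cut the Selmer group down with the prime factors of $d$, in the manner of Mazur and Rubin \cite{MR}.
The main obstacle is the Enriques involution itself.
It forces the fiber above $(s:t)$ into a sublattice of index $(st)^2$ in the space of binary quartics, and we need fibers with $st$ unbounded.
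Statements about almost all binary quartics say nothing about these.
We therefore pass to monic quartics, as Bhargava, Shankar and Swaminathan do in \cite{BSS}.
There the sublattice becomes a congruence condition on the Jacobian, and the results of Bhargava and Ho \cite{BH} give a bound which is uniform in the fiber.

The paper proceeds as follows.
Section \ref{s:basics} describes the geometry of the model and states the results which we quote.
Section \ref{s:Sel} gives a solubility criterion for a single fiber and represents Selmer classes by operators on the lattice $2U$.
Section \ref{s:fib} contains the main estimates, which concern the fibers of a random surface.
Theorem \ref{thm2} is proved in Section \ref{s:K3} and Theorem \ref{thm} in Section \ref{s:Enr}.

\section{Basic Properties}
\label{s:basics}

We write $\omega(n)$ for the number of prime divisors of $n$ and $\Delta(f)$ for the discriminant of a quartic $f$.
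An integral quartic has \emph{type} $(3,1)$, $(2,1,1)$, etc.~at a prime $p$ if $p\nmid\Delta(f)$ and its irreducible factors modulo $p$ have these degrees.

\subsection{Horikawa's model}
\label{ss:model}

The surface $X$ is K3 if the curve $F=0$ is smooth.
The involution $\tau$ is fixed point free if $c_{00}c_{40}c_{04}c_{44}\neq0$.
A general complex Enriques surface arises in this way \cite{Hor}.
Both conditions hold for $F=a_0x^4+a_4y^4$ when $a_0a_4$ is separable.
Hence for each $a_0$ they only fail on a proper closed subset, which we discard.

For $e$ in the multiplicative group of a field $k$ of characteristic zero, put
\[
F^{(e)}=F(s,\sqrt e\,t,x,\sqrt e\,y),\qquad X^{(e)}=X_{de,F^{(e)}}.
\]
The form $F^{(e)}$ has coefficients $c_{ij}e^{(i+j)/2}$, so it is defined over $k$.
Scaling $t,y,z$ by $\sqrt e$ exhibits $X^{(e)}$ as the twist of $X$ by $\tau$ and $k(\sqrt e)$.
Thus $X^{(e)}$ is an \'etale double cover of $Y$, and $Y(k)$ is the union of the images of the sets $X^{(e)}(k)$ for $e\in k^*/k^{*2}$.

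\subsection{Genus one fibrations}

The two projections to $\PP^1$ are genus one fibrations on $X$.
For a primitive vector $P=(s,t)\in\Z^2$, the fiber of the first one is the curve $dz^2=F_P(x,y)$, where $F_P=F(P,x,y)$.
Put $\beta(P)=st\,a_0(P)$.

\begin{Lemma}
\label{lem:dense}
Let $\beta(P)\ne0$. For $F$ outside a proper closed subset and for all $d$ the following holds:
if the fiber $C$ above $P$ has infinitely many rational points, then $X(\Q)$ is Zariski dense.
\end{Lemma}

\begin{proof}
We require that $C$ is smooth and that the second fibration is smooth above the roots of $F_P$.
The latter condition is open.
It holds for $F=a_0x^4+a_4y^4$ with $a_4$ separable and $a_4(P)=0$.

Let $\imath$ be the involution $z\mapsto -z$.
Over the smooth locus of the second fibration, the rule $Q\mapsto[Q]-[\imath Q]$ maps $C$ to the relative Jacobian $J$.
Suppose that infinitely many rational points have torsion image.
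By Mazur's theorem \cite{Mazur}, the image of $C$ then lies in some $J[n]$, which is \'etale over the base.
The map vanishes at the points with $z=0$, so it vanishes identically.
This is absurd, since $\imath$ acts non-trivially on $C$.
Hence infinitely many fibers of the second fibration have infinitely many rational points.
\end{proof}

\begin{Lemma}
\label{lem:indep}
Let $p\geq5$, and let the ten free coefficients of $F$ be uniform in $\Z_p$.
\begin{enumerate}
\item
If $p\nmid\beta(P)$, then $F_P$ is uniform among the quartics with leading coefficient $a_0(P)$.
It has type $(3,1)$ with probability $(1-p^{-2})/3$, and $p^2\mid\Delta(F_P)$ holds with probability $O(p^{-2})$.
\item
If $p\nmid\beta(P)\beta(P')(s^2t'^2-s'^2t^2)$, then $F_P$ and $F_{P'}$ are independent.
\item
If $p\mid\beta(P)$ and $p\nmid\Delta(a_0)$, then $p\mid\Delta(F_P)$ holds with probability $O(p^{-1})$.
\end{enumerate}
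\end{Lemma}

\begin{proof}
For $j\ge1$ the form $a_j$ runs through the span of $s^4,s^2t^2,t^4$ or of $s^3t,st^3$.
Evaluation at $P$, resp.~at $P$ and $P'$, is surjective on both spans under the assumptions of (1), resp.~(2).
The probabilities in (1) are the familiar ones for monic quartics.
In (3), $p$ divides exactly one of $st$ and $a_0(P)$.
Modulo $p$, the form $F_P$ is accordingly an arbitrary even quartic with a given non-zero leading coefficient, or $y$ times an arbitrary cubic.
In neither case does $\Delta$ vanish identically.
\end{proof}

\subsection{Two-descent}
\label{ss:descent}

Let $f$ be a separable integral binary quartic.
We denote the curve $cz^2=f$ by $C^c$ and its Jacobian by $E^c$.
The Galois module $M=E^c[2]$ is independent of $c$.
It consists of the even sets of roots of $f$ modulo complements.
The roots form a torsor under $M$, with class $\alpha\in H^1(\Q,M)$.
Let $\mK_v(c)\subset H^1(\Q_v,M)$ be the image of $E^c(\Q_v)$ under the Kummer map.
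We shall use the following standard facts (cf.~\cite[\S2]{MR}), where $p\geq5$.
\begin{enumerate}[(a)]
\item
$\mK_v(c)$ is its own orthogonal complement for the local Tate pairing, and has dimension at most $3$.
It contains $\alpha_v$ if and only if $C^c(\Q_v)\ne\emptyset$.
\item
If $p\nmid c$ and $p^2\nmid\Delta(f)$, then $\mK_p(c)=H^1_\ur(\Q_p,M)$ and $C^c(\Q_p)\neq\emptyset$.
Indeed the N\'eron model has connected special fiber, and the reduction of $C^c$ is geometrically integral with at most one node.
\item
If $v_p(c)$ is odd and $p\nmid\Delta(f)$, then $\mK_p(c)\cap H^1_\ur(\Q_p,M)=0$.
\item
If $f$ has type $(3,1)$ at $p$, then $H^1(\Q_p,M)=0$.
If it has type $(2,1,1)$, then $H^1_\ur(\Q_p,M)=\F_2$ and $\alpha_p=0$.
\end{enumerate}

We need the converse theorem in the following form.

\begin{Theorem}[\cite{OA}, see {\cite[Corollary 1.3]{CTS}}]
\label{thm:conv}
Let $E$ be an elliptic curve over $\Q$ with $E(\Q)[2]=0$ and $\Sel_2(E)\cong\Z/2\Z$.
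Then $E(\Q)$ has rank one, so that $\Sel_2(E)=E(\Q)/2E(\Q)$.
\end{Theorem}

\subsection{Counting results}

The group $\PGL_2\times\PGL_2$ acts on the forms $\Phi$ of bidegree $(2,2)$, with basic invariants $A_2,A_3,A_4$ of degrees $2,3,4$.
We say that $\Phi$ has \emph{height at most $Z$} if $|A_i|\le Z^i$ for all $i$.
The discriminants of $\Phi$ with respect to the two pairs of variables are binary quartics.
The form $\Phi$ is called \emph{irreducible} if it defines a smooth curve and neither quartic has a rational root.

\begin{Theorem}[Bhargava--Ho {\cite[Theorems 1.1(c), 1.2 and \S7]{BH}}, see also {\cite[\S\S8, 9]{Laga}}]
\label{thm:BH}
\hfill
\begin{enumerate}
\item
Consider the elliptic curves $y^2+A_3y=x^3+A_2x^2+A_4x$ with $A_i\in\Z$ and $|A_i|\le Z^i$, subject to finitely many fixed congruence conditions.
As $Z\to\infty$, the average size of their two-Selmer groups is at most $6+o(1)$.
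\item
There is an absolute constant $c$ with the following property.
Fix an invariant set of $(2,2)$-forms modulo some integer, of density $\rho$.
The irreducible integral forms of height at most $Z$ which reduce into this set fall into at most $(c\rho+o(1))Z^9$ orbits under $\PGL_2(\Z)^2$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Bhargava--Shankar--Wang {\cite[\S4]{BSW}}]
\label{thm:BSW}
Consider the integral polynomials $x^4+g_1x^3+\dots+g_4$ with $|g_i|\le Z^i$, and let $Z\to\infty$.
The upper density of those whose discriminant is divisible by the square of a prime larger than $n$ tends to zero as $n\to\infty$.
\end{Theorem}

\section{Selmer Groups and Lattices}
\label{s:Sel}

\subsection{Set-up}
\label{ss:W}

Let $S$ be a finite set of places containing $\infty,2,3$, and let $\xi=(\xi_v)\in\prod_{v\in S}\Q_v^*/\Q_v^{*2}$.
We call an integral binary quartic $f$ \emph{admissible} if
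\begin{itemize}
\item $f$ has Galois group $\fS_4$;
\item $C^{\xi_v}(\Q_v)\neq\emptyset$ for $v\in S$;
\item $p^2\nmid\Delta(f)$ for $p\notin S$.
\end{itemize}
Throughout this section $f$ is admissible. Define
\[
W=\{\gamma\in H^1(\Q,M);\;\gamma_v\in\mK_v(\xi_v)\text{ for }v\in S,\;\gamma_p\text{ unramified for }p\notin S\}.
\]
Then $0\ne\alpha\in W$, and we put $\bar W=W/\langle\alpha\rangle$.
By (d), a prime $p\notin S$ of type $(2,1,1)$ gives a linear form $\loc_p:\bar W\to\F_2$.

Write $f=ax^4+b_1x^3y+\dots+b_4y^4$ and
\begin{equation}
\label{eq:g}
g(x)=a^3f(x/a,1)=x^4+b_1x^3+ab_2x^2+a^2b_3x+a^3b_4 .
\end{equation}
We have $\Delta(g)=a^6\Delta(f)$, and the curve $z^2=g(x)$ is isomorphic to $C^a$.
By (b), the local conditions of $W$ and $\Sel_2(E^a)$ agree at all $p\notin S$ not dividing $a$. Hence
\begin{equation}
\label{eq:dimW}
\dim W\le\dim\Sel_2(E^a)+3\,(\#S+\omega(a)).
\end{equation}

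\subsection{A solubility criterion}

The following argument is that of Mazur and Rubin \cite[\S3]{MR}.

\begin{Proposition}
\label{prop:crit}
Let $d$ be an integer of class $\xi$ which is squarefree outside $S$.
Assume that $f$ has type $(3,1)$ or $(2,1,1)$ at each prime $p\notin S$ dividing $d$.
Assume further that the forms $\loc_p$ at the primes of the second type are a basis of the dual of $\bar W$.
Then $C^d(\Q)$ is infinite.
\end{Proposition}

\begin{proof}
Let $\Pi$ be the set of primes of the second type.
By (b) and (d), the groups $W$ and $\Sel_2(E^d)$ have the same local conditions outside $\Pi$.
Both lie in the group $W^\Pi$ obtained by dropping the conditions at $\Pi$.
By (a) and Poitou--Tate duality, the image of $W^\Pi$ in $\bigoplus_{\Pi}H^1/H^1_\ur$ is orthogonal to the image of $W$ in $\bigoplus_\Pi H^1_\ur$.
The latter image is everything, so $W^\Pi=W$.
Now (c) shows that $\Sel_2(E^d)$ is the common kernel of the $\loc_p$ on $W$, which is $\langle\alpha\rangle$.
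Since $M(\Q)=0$, Theorem \ref{thm:conv} shows that $C^d\cong E^d$ and that this curve has rank one.
\end{proof}

\subsection{Operators on $2U$}

In order to control the forms $\loc_p$, we attach an integral $(2,2)$-form to each non-zero class in $\bar W$.
For the Selmer group of $z^2=g(x)$ itself this is known \cite{BH}, \cite{SW}.
Our classes satisfy different local conditions, so we need a bound for the denominators.

We identify $2U$, the sum of two hyperbolic planes, with $\Z^2\otimes\Z^2$ equipped with the product of the determinant pairings.
A self-adjoint operator $B$ gives the $(2,2)$-form
\[
\Phi_B(u,v)=\langle u\otimes v,B(u\otimes v)\rangle .
\]
In characteristic different from $2$, this identifies the $(2,2)$-forms with the self-adjoint operators modulo scalars.
The action of $\PGL_2\times\PGL_2$ becomes conjugation.

For odd $p$ we define an invariant function $\chi_p$ on the $(2,2)$-forms over $\F_p$.
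Suppose that the characteristic polynomial $h$ of $B$ has type $(2,1,1)$, with roots $\theta_1,\theta_2\in\F_p$ and eigenvectors $v_1,v_2$. Then we let
\[
\chi_p(\Phi_B)=\left(\frac{\langle v_1,v_1\rangle\langle v_2,v_2\rangle\, h'(\theta_1)h'(\theta_2)}{p}\right).
\]
Otherwise $\chi_p(\Phi_B)=0$.
The value is unchanged if $B$ is translated by a scalar or multiplied by a non-zero scalar.

\begin{Lemma}
\label{lem:mean}
The function $\chi_p$ has mean zero.
\end{Lemma}

\begin{proof}
Fix $h$ of type $(2,1,1)$ and let $A=\F_p[\theta]=\F_p[x]/(h)$.
An operator with characteristic polynomial $h$ is isometric to multiplication by $\theta$ on $A$ with a form $\Tr(\delta uv/h'(\theta))$.
This form has determinant $\Nm(\delta)$.
Hence the orbits of such operators under the orthogonal group correspond to the four classes $\delta=(\delta_1,\delta_2,\delta_3)\in A^*/A^{*2}$ of square norm.
All four have stabiliser $\mu_2(A)$, so they have the same size.
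The value of $\chi_p$ is the Legendre symbol of $\delta_1\delta_2$, which takes each sign twice.
\end{proof}

\begin{Proposition}
\label{prop:lat}
Let $\kappa\neq0$ be an integer which is divisible by $p^{4v_p(\Delta(g))+6}$ for each prime $p$ that lies in $S$ or divides $a$.
For every $\gamma\in\bar W\setminus\{0\}$ there is a self-adjoint operator $B$ on $2U$ such that
\begin{enumerate}
\item the eigenvalues of $B$ are the roots of $g$ multiplied by $\kappa$;
\item $\Phi_B$ is irreducible;
\item $\chi_p(\Phi_B)=(-1)^{\loc_p\gamma}$ for all primes $p\nmid\kappa$ at which $f$ has type $(2,1,1)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $L=\Q(\theta)=\Q[x]/(g)$ and lift $\gamma$ to $W$.
We first construct the quadratic space, then the lattice.

The module $M$ has index two in $M'=\mu_2(L\otimes\bar\Q)/\mu_2$.
Over any extension $k$ of $\Q$, the kernel of $H^1(k,M)\to H^1(k,M')$ is generated by $\alpha$, and there is an exact sequence
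\[
0\to L_k^*/k^*L_k^{*2}\to H^1(k,M')\to\Br(k).
\]
At every place $v$ we have $\gamma_v\in\mK_v(c)$ for some $c$ with $C^c(\Q_v)\neq\emptyset$, namely $c=\xi_v$ or $c=1$.
So $\gamma_v$ comes from the difference of two points $(x_i,z_i)$ on the model $acz^2=g(x)$ of $C^c$, and we may assume $z_i\ne0$.
By \cite{PS}, the image of $\gamma_v$ in $H^1(\Q_v,M')$ is the class of $\delta_v=(x_1-\theta)(x_2-\theta)$.
In particular the image of $\gamma$ in $\Br(\Q)$ vanishes.
Therefore $\gamma$ gives an element $\delta\in L^*$, and $\delta\notin\Q^*L^{*2}$ because $\gamma\notin\langle\alpha\rangle$.

Endow $L$ with the form $\langle u,v\rangle=\Tr(\delta uv/g'(\theta))$, for which $\theta$ is self-adjoint.
Over $\Q_v$ it is similar to the form defined by $\delta_v$.
That form has square determinant $g(x_1)g(x_2)$.
It has the isotropic vector $1$, since $\Tr(\theta^i/g'(\theta))=0$ for $i\le2$.
Thus $L$ is hyperbolic at every place.

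Let $p\notin S$ and $p\nmid a$.
Then $p^2\nmid\Delta(g)$, so $\Z_p[\theta]$ is the maximal order of $L_p$.
As $\gamma$ is unramified at $p$, the class of $\delta$ becomes trivial over the maximal unramified extension of $\Q_p$.
Hence $\delta$ or $p\delta$ has even valuation at all primes above $p$.
After scaling $\delta$ by a rational number, we can write $\delta=uw^2$ with $u\in\Z_p[\theta]^*$ at each such $p$.
The lattice $\Lambda_p=w^{-1}\Z_p[\theta]$ is unimodular and stable under $\theta$.
It equals $\Z_p[\theta]$ for almost all $p$.

At the remaining primes write $\delta=\Delta(g)^2uw^2$, where $u$ has valuation $0$ or $1$ in each factor of $L_p$.
Then $\Delta(g)^2u\in\Z_p[\theta]$.
So $2w^{-1}\Z_p[\theta]$ is an even lattice which is stable under $\theta$, and its determinant has valuation at most $8v_p(\Delta(g))+12$.
Let $\Lambda_p$ be a maximal even overlattice.
It is unimodular because $L_p$ is hyperbolic.
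The index therefore divides $\kappa$, so that $\Lambda_p$ is stable under $\kappa\theta$.

The $\Lambda_p$ define an even unimodular lattice of signature $(2,2)$, which is isometric to $2U$.
We let $B=\kappa\theta$. This gives (1).

The curve $\Phi_B=0$ is smooth since $B$ has distinct eigenvalues.
A rational root of one of the two quartics gives a rational isotropic plane on which $\langle\,\cdot\,,B\,\cdot\,\rangle$ is degenerate.
The plane is its own orthogonal complement, so it contains some $w\ne0$ together with $\theta w$.
Then $\Tr(\delta w^2\theta^i/g'(\theta))=0$ for $i=0,1,2$.
This forces $\delta w^2\in\Q^*$, a contradiction which proves (2).

For $p$ as in (3), we may assume that $\delta=(\delta_1,\delta_2,\delta_3)$ is a unit of square norm in $L_p$, with $\delta_1,\delta_2\in\Z_p^*$.
Since $\alpha_p=0$, we have $\loc_p\gamma=0$ if and only if $\delta\in\Q_p^*L_p^{*2}$.
This holds if and only if $\delta_1\delta_2$ is a square, that is, $\chi_p(\Phi_B)=1$.
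\end{proof}

\section{Fibers of a Random Surface}
\label{s:fib}

\subsection{Outline}

For given $d$, a single fiber meets the conditions of Proposition \ref{prop:crit} with a probability which is exponentially small in $\omega(d)$.
We compensate by trying about $(\log D)^6$ fibers.
For most $F$, we show that many of them have a small group $W$ and have type $(3,1)$ at the small prime factors of $d$ (\ref{ss:good}).
We then show that the large primes behave independently on any two fibers (\ref{ss:equi}).

Fix $K\geq7$ at least as large as all prime divisors of $\Delta(a_0)$.
Let $S$ consist of $\infty$ and the primes up to $K$.
Our parameters are
\[
\lambda=\log\log D,\qquad T=(\log D)^3,\qquad R=\exp(\lambda^2).
\]
Note that $R$ grows faster than any power of $T$.

\subsection{Cells}
\label{ss:cells}

Fix a class $\xi$ as in \ref{ss:W}.
A \emph{cell} $\mC$ is given by a box in $[-1,1]^{10}$ of positive volume for $(c_{ij}/H^j)$ and a residue class for $F$ modulo an integer $N$ composed of the primes in $S$.
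We ask that it comes with a primitive vector $P_0$ modulo $N$ and a compact rectangle $\mR\subset\R^2$ of positive area on which $\beta$ has no zero, subject to the following condition.
Whenever $F\in\mC$ and $P$ lies in
\[
\mP=\{P\in\Z^2\cap T\mR;\; P\text{ primitive},\; P\equiv P_0\bmod N\},
\]
the curve $\xi_vz^2=F_P$ has a $\Q_v$-point for all $v\in S$, and $v_p(\Delta(F_P))<v_p(N)$ for $p\le K$.

\begin{Lemma}
\label{lem:cells}
There are finitely many disjoint cells, independent of $D$ and $H$, with the following property.
For large $H$, they contain all $F\in\mF(H)$ such that $X_{\xi_v,F}(\Q_v)\neq\emptyset$ for $v\in S$, with at most $\#\mF(H)/K$ exceptions.
\end{Lemma}

\begin{proof}
The forms $F$ equidistribute in $[-1,1]^{10}\times\prod_{p\le K}\Z_p^{10}$.
Here the real rescaling is the substitution $y\mapsto y/H$, which does not affect solubility.
The locus where the surface is singular at some $v\in S$ is closed of measure zero.
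Remove a small open neighbourhood of it.
On the complement, solubility is locally constant, so the soluble locus is compact.
At each point of this locus the $\Q_v$-points are Zariski dense in the surface.
Hence some smooth fiber with $\beta\neq0$ has a $\Q_v$-point.
This persists under small changes of $F$ and of the fiber.
It remains to take a finite subcover and subdivide it.
\end{proof}

For the rest of this section we fix a cell $\mC$.
Probabilities and expectations refer to a uniform $F\in\mC\cap\mF(H)$, and they are understood as upper limits for $H\to\infty$ with $D$ fixed.
The reductions of $F$ at distinct primes outside $S$ are then uniform and independent.
The symbol $o(1)$ refers to $D\to\infty$.
Both $o(1)$ and $\ll$ may depend on $a_0$, $K$ and $\mC$, whereas the constants in $O(\cdot)$ are absolute.

M\"obius inversion shows that $\#\mP\asymp T^2$.
It also shows that $\mP$ equidistributes in $\PP^1(\Z/n\Z)$ with relative error $o(1)$, uniformly for $n\le T^{1/10}$ prime to $S$.
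For $P\in\mP$ we have $|s|,|t|\asymp T$ and $|a_0(P)|\asymp T^4$.
Distinct points of $\mP$ have distinct ratios $s^2:t^2$, because $\mR$ lies in one quadrant.
If $F_P$ is admissible, we write $W_P$ and $\bar W_P$ for its groups from \ref{ss:W}.

\subsection{Size of the Selmer groups}

The point of the next lemma is that the index $(st)^2$ does not show up in the bound.

\begin{Lemma}
\label{lem:size}
Uniformly for $P\in\mP$, the probability that $F_P$ is admissible with $\dim W_P>\lambda/2$ is $\ll2^{-\lambda/4}$.
\end{Lemma}

\begin{proof}
Let $f=F_P$ and $a=a_0(P)$.
Since $\log|a|\ll\lambda$, we have $\omega(a)=o(\lambda)$.
By \eqref{eq:dimW} and Markov's inequality, it suffices to show that $\#\Sel_2(E^a)$ has expectation $\ll1$.
For this we may let $F$ run through all forms in $\mF(H)$ with $\Delta(F_P)\neq0$.

On $\mF(H)$ the coefficients $b_j=a_j(P)$ are independent and satisfy $b_j\ll T^4H^j$.
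We have $b_j\in n_j\Z$ with $n_1=n_3=|st|$ and $n_2=n_4=1$.
As a linear form in the $c_{ij}$, $b_j$ has coefficients of size $T^4$ with greatest common divisor $n_j$.
So it takes each value with probability $\ll n_j/(T^4H^j)$.

With $g$ as in \eqref{eq:g}, let
\begin{equation}
\label{eq:G}
G(x)=4^4g\bigl((x-b_1)/4\bigr)=x^4+G_2x^2+G_3x+G_4 .
\end{equation}
Here $G_j$ is the sum of $4^ja^{j-1}b_j$ and an integral polynomial in $a,b_1,\dots,b_{j-1}$.
The Jacobian $E^a$ of $z^2=G(x)$ is the curve in Theorem \ref{thm:BH} (1) with
\[
(A_2,A_3,A_4)=(-2G_2,\;2G_3,\;G_2^2-4G_4),\qquad A_i\ll(T^4H)^i .
\]
Fix $b_1$.
The map $(b_2,b_3,b_4)\mapsto(A_2,A_3,A_4)$ is triangular.
It takes $\Z\times n_3\Z\times\Z$ bijectively onto a set which is defined by finitely many congruence conditions and has density $1/(2^{22}a^6n_3)$.
This set only depends on $b_1$ modulo $2^{22}a^6n_3$.
Thus for given $D$ only finitely many such sets occur, and Theorem \ref{thm:BH} (1) applies to all of them at once.
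For large $H$, the expectation of $\#\Sel_2(E^a)$ conditional on $b_1$ is therefore
\[
\ll\frac{n_3}{T^{12}H^9}\cdot\frac{(T^4H)^9}{a^6n_3}=\frac{T^{24}}{a^6}\ll1 .\qedhere
\]
\end{proof}

\subsection{Good fibers}
\label{ss:good}

Let $m$ be a squarefree positive integer prime to $S$, and put $\sigma(m)=\sum_{p\mid m}1/p$.
We call $P\in\mP$ \emph{good} for $F$ and $m$ if $F_P$ is admissible, $\dim W_P\le\lambda/2$, and $F_P$ has type $(3,1)$ at all $p\mid m$.

\begin{Proposition}
\label{prop:good}
Uniformly for $\omega(m)\le\lambda^{1/3}$, the probability that there are fewer than $(\log D)^5$ good points is at most $O(\sigma(m)+1/K)+o(1)$.
\end{Proposition}

\begin{proof}
We may assume $\sigma=\sigma(m)\le1$.
Let $w_P=\prod_{p\mid m}3/(1-p^{-2})$ if $\beta(P)$ is prime to $m$ and $F_P$ has type $(3,1)$ at all $p\mid m$.
Otherwise let $w_P=0$.
Then $w_P\le4^{\omega(m)}$.
Let $w$ be the average of $w_P$ over $\mP$.
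We first show that $w$ is usually close to $1$.

By Lemma \ref{lem:indep}, $w_P$ has expectation $1$ if $\beta(P)$ is prime to $m$.
Moreover $w_Pw_{P'}$ has expectation at most $4^k$, where $k$ is the number of primes $p\mid m$ dividing $s^2t'^2-s'^2t^2$.
The condition $p\mid\beta(P)$ confines $P$ to at most six points of $\PP^1(\F_p)$.
For given $P'$, the condition $p\mid s^2t'^2-s'^2t^2$ confines it to at most two.

Split the primes of $m$ at $z_0=\exp(\lambda^{1/2})$.
The proportion of pairs $(P,P')$ for which one of the two conditions holds at some prime above $z_0$ is $\ll\omega(m)(1/z_0+1/T)$.
This is $o(1)$ even after multiplication by $4^{\omega(m)}$.
The primes up to $z_0$ have product at most $\exp(\lambda^{5/6})\le T^{1/10}$, so equidistribution applies to them.
It follows that $w$ has expectation at least $1-6\sigma-o(1)$, and that $w^2$ has expectation at most
\[
\prod_{p\mid m}\Bigl(1+\frac6p\Bigr)+o(1)=1+O(\sigma)+o(1).
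\]
By Chebyshev's inequality, $w\geq1/2$ outside a set of probability $O(\sigma)+o(1)$.

Next we bound the expected contribution to $w$ of the points which are not good.
For each $P$, the types $(4)$ and $(3,1)$ both occur at some prime with probability one.
Then $F_P$ has Galois group $\fS_4$.
By Lemma \ref{lem:size}, the admissible fibers with $\dim W_P>\lambda/2$ contribute $\ll4^{\omega(m)}2^{-\lambda/4}=o(1)$.

It remains to treat the event that $p^2\mid\Delta(F_P)$ for some $p>K$.
If $w_P\neq0$, then $p\nmid m$, and for such $p$ the event is independent of $w_P$.
For fixed $P$, the polynomial $g$ lies in a box as in Theorem \ref{thm:BSW} with $Z\asymp T^4H$, and it takes each value with probability at most $H^{-10}$.
So the primes larger than $n$ are negligible as $n\to\infty$, and we may sum the local probabilities.
By Lemma \ref{lem:indep}, the expected contribution of $P$ is
\[
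O\Bigl(\sum_{p>K}\frac1{p^2}+\sum_{p>K,\;p\mid\beta(P)}\frac1p\Bigr).
\]
The primes above $T^{1/10}$ add $o(1)$ to the second sum.
By equidistribution, the average over $\mP$ is thus $O(1/K)+o(1)$.

By Markov's inequality, the points which are not good contribute at most $1/4$ to $w$, outside a set of probability $O(1/K)+o(1)$.
Outside both exceptional sets there are at least $4^{-\omega(m)-1}\#\mP\geq(\log D)^5$ good points.
\end{proof}

\subsection{Equidistribution at large primes}
\label{ss:equi}

We group the primes $p>R$ according to their class modulo $8\prod_{q\le K}q$ (product over primes) and the integer part of $\log p\,\log D$.
The groups which contain a prime up to $D$ are called \emph{blocks}.
There are $\ll(\log D)^2$ of them.
A block is \emph{large} if it has at least $\sqrt R$ elements.

Let $F_P$ be admissible and $p>R$.
The \emph{symbol} of $p$ at $P$ is $*$ if $F_P$ has type $(3,1)$ at $p$.
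It is the linear form $\loc_p$ on $\bar W_P$ if $F_P$ has type $(2,1,1)$.
For the other primes it is undefined.
The frequencies to be expected are
\[
\nu_P(*)=\frac13,\qquad\nu_P(\varphi)=\frac1{4\,\#\bar W_P}\quad\text{for each linear form $\varphi$ on $\bar W_P$}.
\]
Chebotarev's theorem is of no use here, as our primes stay bounded while $H\to\infty$.
The next proposition replaces it.

\begin{Proposition}
\label{prop:equi}
Let $\eta=(\log D)^{-12}$.
Outside a set of probability $o(1)$, the following holds for all large blocks $\mB$, all $P\neq P'$ in $\mP$ with $F_P,F_{P'}$ admissible, and all possible symbols $\varphi,\varphi'$.
\begin{enumerate}
\item The proportion of $p\in\mB$ with symbol $\varphi$ at $P$ is within $\eta$ of $\nu_P(\varphi)$.
\item The proportion of $p\in\mB$ with symbols $\varphi$ at $P$ and $\varphi'$ at $P'$ is within $\eta$ of $\nu_P(\varphi)\nu_{P'}(\varphi')$.
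\end{enumerate}
\end{Proposition}

\begin{proof}
We attach the following test functions $u:\mB\to\{0,\pm1\}$ to $P$.
The first is the constant $1$, and the second is the indicator $u_*$ of type $(3,1)$.
For $\gamma\in\bar W_P$ we let $u_\gamma(p)=(-1)^{\loc_p\gamma}$ if $p$ has type $(2,1,1)$, and $u_\gamma(p)=0$ otherwise.
There are thus four kinds of test functions, to which we assign values $\bar u$:
\[
\begin{array}{c|cccc}
u&1&u_*&u_0&u_\gamma\;(\gamma\ne0)\\
\hline
\bar u&1&1/3&1/4&0
\end{array}
\]
The indicator of a symbol $\varphi\ne*$ is the average of $(-1)^{\varphi(\gamma)}u_\gamma$ over $\gamma\in\bar W_P$.
Hence it suffices to show that
\begin{equation}
\label{eq:test}
\Bigl|\frac1{\#\mB}\sum_{p\in\mB}u(p)u'(p)-\bar u\,\bar u'\Bigr|\le\eta
\end{equation}
for all test functions $u$ at $P$ and $u'$ at $P'$.

To each test function we attach a \emph{witness}.
For the first three kinds it is the polynomial $G$ from \eqref{eq:G}.
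For $u_\gamma$ with $\gamma\ne0$ it is the orbit of $\Phi_B$ from Proposition \ref{prop:lat}.
Here we take $\kappa=N^{10}a_0(P)^{34}$, which is allowed since $\Delta(g)=a^6\Delta(f)$.
This integer does not depend on $F$ and has no prime factor above $R$.
The eigenvalues of $B$ are $\ll\kappa T^4H$.
Over $\C$, the operator $B$ can be diagonalised by the special orthogonal group.
So $\Phi_B$ has height at most $Z$ for some $Z\asymp T^{140}H$, and we may also assume $|G_i|\le Z^i$.
In all four cases the witness determines $G$.

For each kind, $u(p)$ is a fixed function of the reduction of the witness modulo $p$.
The mean of this function over all polynomials $x^4+G_2x^2+G_3x+G_4$, resp.~all $(2,2)$-forms, over $\F_p$ is $\bar u+O(1/p)$.
For the last kind this is Lemma \ref{lem:mean}.
Prescribe all values $u(p)$, $p\in\mB$, and let $\rho$ be the probability of these values when the reductions are uniform and independent.
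Then the number of possible witnesses with these values is at most $O(\rho Z^9)$, up to an error of lower order in $H$.
For polynomials this is clear, and for orbits it is Theorem \ref{thm:BH} (2).

Now fix $\mB$, $P$, $P'$ and the kinds of $u$ and $u'$.
For uniform and independent reductions, \eqref{eq:test} fails with probability $O(\eta^{-2}/\#\mB)$ by Chebyshev's inequality.
Hence it fails for $\ll\eta^{-2}R^{-1/2}Z^{18}$ pairs of witnesses.
A pair of witnesses determines $(F_P,F_{P'})$ up to the choice of $a_1(P)$ and $a_1(P')$, which leaves $\ll T^8H^2$ possibilities.
Evaluation at $P$ and $P'$ has rank two on the space of each $a_j$, $j\geq1$.
So each value of $(F_P,F_{P'})$ is taken by a proportion of at most $\prod_jH^{-2j}=H^{-20}$ of $\mF(H)$.
The probability that \eqref{eq:test} fails for some $u,u'$ of the given kinds is therefore
\[
\ll\eta^{-2}R^{-1/2}Z^{18}\,T^8H^{-18}\ll T^{O(1)}R^{-1/2}.
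\]
Summing over the $\ll T^{O(1)}$ choices of $\mB$, $P$, $P'$ and the kinds gives $o(1)$.
\end{proof}

\section{K3 Surfaces}
\label{s:K3}

We keep the notation of Section \ref{s:fib} and prove the following stronger form of Theorem \ref{thm2} (1).

\begin{Theorem}
\label{thm:K}
Consider the pairs $(d,F)$ such that $X(\Q_v)\neq\emptyset$ for $v=\infty$ and all primes $v\le K$, but $X(\Q)$ is not Zariski dense.
They have upper density $O(1/K)$.
\end{Theorem}

\subsection{Grids}

As in Smith's work \cite{Smith}, we arrange the twists in product sets.
A \emph{grid} is a set
\[
\Gamma=\{m_0\,p_1\cdots p_r;\;p_i\in\mB_i\}.
\]
Here $\mB_1,\dots,\mB_r$ are distinct large blocks with $\lambda/2\le r\le2\lambda$, and $m_0\ne0$ is an integer without prime factors above $R$ such that $\omega(m_0)\le\lambda^{1/3}$.

Distinct grids are disjoint.
All elements of a grid have the same class $\xi$, and their ratios are at most $\exp(2\lambda/\log D)\le2$.

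\begin{Lemma}
\label{lem:grid}
All but $o(D)$ integers $d$ with $0<|d|\le D$ lie in a grid.
\end{Lemma}

\begin{proof}
The average number of prime factors up to $R$ is $O(\log\lambda)$, and $\omega(d)$ has normal order $\lambda$.
This gives the bounds on $\omega(m_0)$ and $r$ for almost all $d$.
The sum of $1/p$ over all blocks which are not large is $\ll(\log D)^2R^{-1/2}=o(1)$.
The sum of $1/p$ over a single block is $O(1/\log D)$.
Hence the proportion of $d$ divisible by $pp'$ with $p,p'$ in the same block, possibly equal, is $O(\lambda/\log D)$.
\end{proof}

\subsection{Twists in a grid}

Let $\Gamma$ be a grid of class $\xi$, and assume that the prime-to-$S$ part $m$ of $|m_0|$ is squarefree.

\begin{Lemma}
\label{lem:twist}
Let $F$ lie in a cell for $\xi$.
Assume that $F$ satisfies the conclusion of Proposition \ref{prop:equi} and that at least $(\log D)^5$ points are good for $F$ and $m$.
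Then for all $d\in\Gamma$ outside a proportion $o(1)$, some fiber $dz^2=F_P$ with $P\in\mP$ has infinitely many rational points.
The bound is uniform in $F$ and $\Gamma$.
\end{Lemma}

\begin{proof}
Let $\mG$ be the set of good points.
Choose $d\in\Gamma$ uniformly, so that $p_1,\dots,p_r$ are independent.
For $P\in\mG$ put $n=\dim\bar W_P\le r$, and let $\mE_P$ be the following event:
\begin{itemize}
\item the symbols of $p_1,\dots,p_n$ at $P$ form a basis of the dual of $\bar W_P$;
\item the symbols of $p_{n+1},\dots,p_r$ at $P$ equal $*$.
\end{itemize}
By Proposition \ref{prop:crit} it suffices that some $\mE_P$ occurs.

With the frequencies $\nu_P$, the event $\mE_P$ would have probability
\[
q_P=3^{n-r}\,4^{-n}\prod_{i=1}^n(1-2^{-i})\geq4^{-r-1}\geq\tfrac14(\log D)^{-3}.
\]
At two good points, a prime has at most $(2^r+1)^2$ pairs of symbols.
Replace the true frequencies by the expected ones, one block at a time.
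By Proposition \ref{prop:equi}, the events $\mE_P$ and $\mE_P\cap\mE_{P'}$ for $P\neq P'$ have probabilities $q_P$ and $q_Pq_{P'}$, up to an error of at most
\[
r\,(2^r+1)^2\eta=O\bigl((\log D)^{-9}\bigr)=o(q_Pq_{P'}).
\]
Consider the average over $P\in\mG$ of the indicator of $\mE_P$ divided by $q_P$.
It has mean $1+o(1)$ and variance at most $O((\log D)^3/\#\mG)+o(1)=o(1)$.
So it vanishes with probability $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:K}}

For each of the finitely many classes $\xi$ choose cells as in Lemma \ref{lem:cells}.
Let $\Gamma$ be a grid with $m$ squarefree.
In each cell for its class we apply Propositions \ref{prop:good} and \ref{prop:equi}, followed by Lemma \ref{lem:twist}.
For fixed $D$ the set $\mP$ is finite, so the forms excluded in Lemma \ref{lem:dense} are negligible as $H\to\infty$.
We find that the pairs in the theorem make up a proportion of at most
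\[
O(\sigma(m)+1/K)+o(1)
\]
of $\Gamma\times\mF(H)$, in the upper limit for $H\to\infty$.

Now sum over the grids which meet $[-D,D]$.
They are disjoint and lie in $[-2D,2D]$.
We have
\[
\sum_{0<|d|\le2D}\;\;\sum_{p\mid d,\;p>K}\frac1p\;\le\;4D\sum_{p>K}\frac1{p^2}=O(D/K).
\]
The same bound holds for the number of $d$ which are not squarefree outside $S$.
Together with Lemma \ref{lem:grid} this proves the theorem. \qed

\subsection{Local solubility}

\begin{Lemma}
\label{lem:loc}
Let $p\geq7$ and $p\nmid\Delta(a_0)$.
For $(d,F)$ outside a subset of $\Z_p^{11}$ of measure $O(p^{-2})$ defined modulo $p^2$, we have $X^{(e)}(\Q_p)\neq\emptyset$ for all $e\in\Z_p^*$.
\end{Lemma}

\begin{proof}
There are two square classes of units.
For each of them, the free coefficients of $F^{(e)}$ are uniform, and its leading form is separable modulo $p$.
So it suffices to treat $e=1$.
There are at least $(p-5)/2$ points $P$ with $p\nmid\beta(P)$ and distinct ratios $s^2:t^2$ modulo $p$.

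If $p\nmid d$, pick one of them.
By (b) the fiber has a $\Q_p$-point unless $p^2\mid\Delta(F_P)$, which has probability $O(p^{-2})$.
The case $p\mid d$ has probability $1/p$.
Then it suffices that some $F_P$ has type $(3,1)$, since a simple root gives a point with $z=0$.
By Lemma \ref{lem:indep} and Chebyshev's inequality, this fails with probability $O(1/p)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\label{ss:pf2}

The first statement follows from Theorem \ref{thm:K} as $K\to\infty$.
Let $\rho_v$ be the local probability that $X(\Q_v)\neq\emptyset$.
It is positive, since there is a point with $s=x=0$ whenever $dc_{44}$ is a non-zero square.
By Lemma \ref{lem:loc} we have $\prod_v\rho_v>0$.
Local solubility is locally constant outside a closed set of measure zero.
So the pairs which are soluble at all $v\in S$ have density $\prod_{v\in S}\rho_v$.
They include all pairs with $X(\Q)\ne\emptyset$, and the difference has upper density $O(1/K)$ by Theorem \ref{thm:K}.
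Letting $K\to\infty$ gives the second statement. \qed

\section{Enriques Surfaces}
\label{s:Enr}

Local points of $Y$ at different places need not lift to the same twist $X^{(e)}$.
We have to find a global $e$ in prescribed square classes at $S$.
This requires an extra prime factor $\ell$ of $e$, at which $X^{(e)}$ tends to have no points.
The remedy is to take for $\ell$ a suitable divisor of $d$.

\subsection{Choice of the twist}

\begin{Lemma}
\label{lem:e}
There is a finite set $\mE$ of non-zero integers, each with exactly one prime factor $\ell>K$, such that the following holds outside a set of pairs $(d,F)$ of upper density at most $1/K$.
Every class $\xi\in\prod_{v\in S}\Q_v^*/\Q_v^{*2}$ contains some $e\in\mE$ with $X^{(e)}(\Q_\ell)\neq\emptyset$.
\end{Lemma}

\begin{proof}
Given $\xi$, choose an integer $e_\xi$ supported on $S$ with the sign and the parities of the valuations of $\xi$.
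Then $e=e_\xi\ell$ has class $\xi$ for all primes $\ell$ in a suitable invertible residue class.
At $s=x=0$, $t=y=1$, the equation of $X^{(e)}$ reads $dez^2=c_{44}e^4$.
So $X^{(e)}(\Q_\ell)\ne\emptyset$ as soon as $\ell$ divides $d$ and $c_{44}e_\xi d/\ell$ is a non-zero square modulo $\ell$.
This condition has density
\[
\frac{\ell-1}{\ell^2}\cdot\frac{\ell-1}{2\ell}\geq\frac1{4\ell},
\]
and the conditions for distinct $\ell$ are independent.
By Dirichlet's theorem, the sum of $1/\ell$ over the residue class diverges.
Hence finitely many $\ell$ suffice to make the density of failure as small as we please.
We do this for each of the finitely many $\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Fix $K$, and take $\mE$ from Lemma \ref{lem:e}.
For $e\in\mE$, the map $(d,F)\mapsto(de,F^{(e)})$ is injective.
It sends the box with parameters $(D,H)$ into the box with parameters $(|e|D,e^4H)$ for the separable leading form $a_0(s,\sqrt e\,t)$.
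Taking preimages therefore increases upper densities by at most a factor depending on $e$.

Apply Theorem \ref{thm:K} to these finitely many leading forms, with a sufficiently large $K'>K$ in place of $K$.
Outside a set of pairs $(d,F)$ of upper density at most $1/K$, we obtain for all $e\in\mE$ the implication
\begin{equation}
\label{eq:impl}
X^{(e)}(\Q_v)\neq\emptyset\text{ for $v=\infty$ and all $v\le K'$}\;\;\Longrightarrow\;\; X^{(e)}(\Q)\text{ is Zariski dense}.
\end{equation}
We also discard the exceptional set of Lemma \ref{lem:e} and those of Lemma \ref{lem:loc} for $K<p\le K'$.
Altogether we have discarded a set of upper density $O(1/K)$.

Let $(d,F)$ be one of the remaining pairs, and assume that $Y(\Q_v)\ne\emptyset$ for all $v\in S$.
By \ref{ss:model} there is a class $\xi$ with $X^{(\xi_v)}(\Q_v)\neq\emptyset$ for $v\in S$.
Lemma \ref{lem:e} gives some $e\in\mE$ of class $\xi$ such that $X^{(e)}$ is also soluble at $\ell$.
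At all other primes up to $K'$, the integer $e$ is a unit, so $X^{(e)}$ is soluble there by Lemma \ref{lem:loc}.
By \eqref{eq:impl}, $X^{(e)}(\Q)$ is Zariski dense, and hence so is $Y(\Q)$.

Thus Theorem \ref{thm:K} holds with $Y$ in place of $X$.
The local probabilities for $Y$ are at least those for $X$.
Both statements of Theorem \ref{thm} now follow as in \ref{ss:pf2}. \qed

\subsection{Comments}

Our results are statistical, and they do not settle Skorobogatov's conjecture for any prescribed surface.
They concern the split model \eqref{eq:F} and make no claim about other Galois forms of Horikawa's construction.

The order of the limits enters the proof in an essential way.
It amounts to boxes with $D\to\infty$ and $H\geq H_0(D)$, for a function $H_0$ which we have not made explicit.
The case of a fixed $d$ remains open.
In our argument the prime factors of $d$ also make the two-Selmer rank of the fiber odd.
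Without them, this approach would call for information on the root numbers of the fibers.

\end{document}
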